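\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\hx}{\hat x}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}

\title[Invariant webs and repeated exponents]{Endomorphisms of projective
space with an invariant web or a repeated Lyapunov exponent}
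\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We classify the endomorphisms of $\P^n$ that preserve a web, and prove
  that all other endomorphisms have simple Lyapunov spectrum.
\end{abstract}

\maketitle

\section*{Introduction}
A holomorphic dynamical system that preserves a geometric structure is
expected to have a very particular form. Dabija and Jonsson~\cite{DJ1}
confirmed this for pencils of plane curves. Here we treat arbitrary webs on
complex projective space, and we show that the resulting list of maps also
accounts for every coincidence among Lyapunov exponents.

To state the result, let $f:\P^n\to\P^n$, $n\ge2$, be an endomorphism of
algebraic degree $d>1$. Let $\mu$ be its measure of maximal entropy and
$\chi_1\le\dots\le\chi_n$ the Lyapunov exponents of $\mu$;
see~\cite{DS} for background. A \emph{web} assigns algebraically to a general
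point of $\P^n$ a nonempty finite set of tangent subspaces of some dimension
$0<p<n$. We impose no integrability condition. For a rational map $g$ of
$\P^1$, let $g^{(n)}$ be the endomorphism of $\Sym^n\P^1=\P^n$ induced by
$g\times\dots\times g$.

\begin{mainthm}
  Suppose that $f$ preserves a web, or that two of its Lyapunov exponents
  coincide. Then, after replacing $f$ by an iterate, one of the following
  holds.
  \begin{itemize}
  \item[(i)] $f$ is \emph{fibered}: for some $0<k<n$ and in suitable
    homogeneous coordinates, the first $k+1$ components of $f$ depend only
    on $x_0,\dots,x_k$.
  \item[(ii)] $f$ is \emph{symmetric}: $\Phi\circ f=g^{(n)}\circ\Phi$ for
    some $g$. Here either $\Phi$ is a linear isomorphism, or $n=2$ and
    $\Phi$ is $[x^2:y^2:z^2]$ or $[xz:y^2:z^2]$ in suitable coordinates on
    the source and the target.
  \item[(iii)] $f$ is a \emph{Latt\`es map}: $f\circ q=q\circ F$, where $F$
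    is an affine map of an abelian variety $A$ and $q:A\to\P^n$ is finite
    and surjective.
  \item[(iv)] $f$ is a \emph{Chebyshev map}:
    $f(q(z))=q(z_1^d,\dots,z_n^d)$ for a dominant rational map
    $q:(\C^*)^n\dto\P^n$.
  \end{itemize}
  Conversely, all these maps preserve webs, and in cases (ii)--(iv) we have
  $\chi_1=\dots=\chi_n$.
\end{mainthm}

We call $f$ \emph{special} if an iterate is of one of these four types. The
theorem gives a dichotomy: \emph{if no iterate of $f$ is fibered, then the
Lyapunov exponents are either all distinct or all equal}, and they are all
equal exactly when an iterate is of type (ii), (iii) or (iv).

For $n=2$, invariant webs were classified by Favre and Pereira~\cite{FP},
following the work of Dabija and Jonsson on pencils and on webs of
lines~\cite{DJ1,DJ2}. To our knowledge the assertion about exponents is new
even in the plane. It should be compared with the bound
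$\chi_1\ge\frac12\log d$ of Briend and Duval~\cite{BD1}, and with the theorem
of Berteloot and Dupont~\cite{BeD} that all exponents equal $\frac12\log d$
only for Latt\`es maps. It is also an analogue of the simplicity criteria for
random matrices~\cite{GR,GM} and for cocycles over shifts~\cite{AV1}. We make
no hyperbolicity, bunching or genericity assumption.

The proof has two parts. In Sections~\ref{sec:red}--\ref{sec:struct} we
study ramification divisors, in the spirit of~\cite{DJ1}, and show that a map
preserving a rational geometric structure of any order is special. The
analogous result on $\P^1$ is due to Casale~\cite{Ca}. In
Sections~\ref{sec:forms}--\ref{sec:simple} we attach holomorphic forms to
backward orbits. If $f$ is not special, these forms satisfy no algebraic
relation beyond those preserved by all coordinate changes. A repeated
exponent would produce such a relation, by Ledrappier's invariance principle.
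The converse statement is checked in Section~\ref{sec:remarks}.

\section{Distributions and parabolic maps}\label{sec:red}
Write $X=\P^n$ and let $\tilde f$ be a homogeneous lift of $f$ to $\C^{n+1}$.
We pass to iterates freely. Two remarks will be used for $f$ and for its
lifts $F$ to finite covers. First, a finite set of prime divisors that
contains the components of the preimages of its members is permuted by $F$,
so each member is totally invariant for an iterate. Second, if $F^*L\equiv dL$
with $L$ ample and $C$ is a totally invariant prime divisor, then $F^*C=dC$,
as one sees by intersecting with $L^{n-1}$.

The first lemma uses the trace argument of Kawakami and Totaro~\cite{KT}.
Related arguments were recently used to prove that totally invariant
subvarieties are linear~\cite{LM,MY}.

\begin{lem}\label{L:dist}
  If $f$ preserves a saturated subsheaf $\cD\subset T_X$ of rank $0<p<n$,
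  then an iterate of $f$ is fibered.
\end{lem}
\begin{proof}
  The subsheaf $\cE=\cD\otimes K_X$ of $\Omega_X^{n-1}$ is stable under the
  pullback and the trace of forms, since this can be checked at general
  points. Their composition is multiplication by $d^n$. Hence $H^i(\cE(j))$
  injects into $H^i(\cE(d^mj))$ for all $m$, and vanishes for $i,j>0$ by
  Serre vanishing. Thus $H^i(\cD(j))=0$ for $i>0$ and $j\ge-n$.

  Set $W=H^0(\cD(-1))\subset H^0(T_X(-1))=\C^{n+1}$. Then $\dim W\le p$ and
  $W\otimes\cO(1)\to\cD$ is injective. Its cokernel $\cQ$ satisfies
  $H^i(\cQ(j))=0$ for all $i$ and $-n\le j\le-1$. By Beilinson's
  theorem~\cite{Be}, $\cQ$ is a trivial vector bundle.

  Suppose $W\ne0$. As $\Hom(\cO(1),f^*\cQ)=0$, the map $f$ preserves
  $W\otimes\cO(1)$, so it permutes the fibers of the linear projection with
  center $\P(W)$. In adapted coordinates the first $k+1$ components of
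  $\tilde f$ are then $uG_i(x_0,\dots,x_k)$, where $k=n-\dim W$ and the $G_i$
  have no common factor. The polynomial $u$ is constant, for otherwise it
  would share a zero with the other $n-k$ components. So $f$ is fibered.

  Suppose $W=0$. Then $\cD$ is trivial and $Df:\cD\to f^*\cD$ is a constant
  invertible matrix. An eigenvector is a global vector field, induced by a
  nonscalar matrix $A$ of size $n+1$, and we get
  \[
    \tilde f(e^{tA}x)=e^{t(cA+c')}\tilde f(x),\qquad c\ne0 .
  \]
  Take $x$ general and compare growth as $t\to\infty$ in $\C$, using
  $\|\tilde f(y)\|\asymp\|y\|^d$. This gives $d\Pi=c\Pi+c'$, where $\Pi$ is
  the convex hull of the spectrum of $A$. If $\Pi$ were a point, then after
  removing the exponential factor the two sides would be polynomials in $t$
  of degrees $dl$ and $l$ with $l\ge1$. This is impossible. So the similarity
  $\lambda\mapsto(c\lambda+c')/d$ has finite order, and after iterating we
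  have $c=d$ and $c'=0$.

  For a vertex $\lambda$ of $\Pi$, let $L_\lambda$ be the corresponding
  generalized eigenspace of linear forms. The generalized
  $d\lambda$-eigenspace of forms of degree $d$ is $\Sym^dL_\lambda$, so
  $\tilde f^*L_\lambda\subset\Sym^dL_\lambda$. Either some $L_\lambda$, or the
  sum of two of them, has dimension between $2$ and $n$. Thus $f$ is fibered.
\end{proof}

Let $e_f(C)$ be the ramification index of $f$ along a prime divisor $C$. Call
$f$ \emph{parabolic} if there are weights $\nu(C)\in\{1,2,\dots,\infty\}$,
almost all equal to $1$, such that $\nu(f(C))=e_f(C)\nu(C)$ for all $C$.
Equivalently, the ramification divisor of $f$ is $f^*\Delta-\Delta$, where
$\Delta=\sum(1-1/\nu(C))C$.

\begin{lem}\label{L:par}
  A parabolic map is special.
\end{lem}
\begin{proof}
  We have $\deg\Delta=n+1$. The map $f$ lifts to the index one cover of
  $(X,\Delta)$, where the boundary becomes reduced and totally invariant.
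  Such a pair is log canonical~\cite[Corollary~3.3]{BH}, and hence so is
  $(X,\Delta)$.

  We can now apply the structure theorem of Moraga, Y\'a\~nez and Yeong for
  log Calabi--Yau pairs with a polarized endomorphism
  \cite[Theorem~1.4]{MYY}. It provides a morphism $\pi:Y\to X$, which is a
  finite morphism followed by a birational one extracting only log canonical
  places, with the following properties. We have
  $\pi^*(K_X+\Delta)=K_Y+B$ with $B$ reduced. The variety $Y$ is fibered over
  an abelian variety $A$, the general fiber is toric, and $B$ cuts out its
  toric boundary. In particular $B$ contains all $\pi$-exceptional divisors,
  and a prime divisor not in $B$ has ramification index $\nu(C)$ over its
  image $C$.

  To lift $f$ we enlarge the cover. Consider all covers of $X$ of degree at
  most $\deg\pi$ whose ramification indices over each $C$ with
  $\nu(C)<\infty$ divide $\nu(C)$. There are finitely many, since
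  $\pi_1(X\setminus\Delta)$ is finitely generated. The components of their
  pullbacks by $f$ are again of this kind. So $f$ lifts to an endomorphism
  $F$ of their compositum $Y_0$. The cover $Y_0\to X$ is Galois, and by
  Abhyankar's lemma $\C(Y_0)/\C(Y)$ is unramified along the divisors of
  $Y\setminus B$.

  If $\dim A=n$, then $Y=A$ and $B=0$. Hence $Y_0$ is an abelian variety and
  $f$ is a Latt\`es map.

  If $0<\dim A<n$, then $Y_0$ is uniruled, because \'etale covers of tori are
  tori. The holomorphic $1$-forms on a resolution of $Y_0$ therefore span a
  subsheaf of rank strictly between $0$ and $n$. Its kernel is invariant
  under $F$ and under the Galois group, and Lemma~\ref{L:dist} applies.

  If $\dim A=0$, then $Y_0$ is birational to a torus $T$ whose prime divisors
  are those of $Y_0$ not lying over $\lfloor\Delta\rfloor$. So $F$ preserves
  the units of $T$ and is a monomial map, with some matrix $M$. Write
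  $q:T\to X$ using Laurent polynomials without a common factor. Then
  $\tilde f\circ q$ and $q\circ F$ agree up to a monomial. Hence the Newton
  polytope $\Pi$ of $q$ is such that $M^t\Pi$ is a translate of $d\Pi$. As
  $q$ is dominant, $\Pi$ has interior points, so $M/d$ has finite order. An
  iterate of $f$ is thus a Chebyshev map.
\end{proof}

\section{Invariant splittings}\label{sec:split}
In this section we prove the following.

\begin{prop}\label{P:split}
  Suppose that $f$ preserves an unordered splitting
  $T_xX=E_1\oplus\dots\oplus E_m$, $m\ge2$, depending algebraically on a
  general point $x$. Then $f$ is special.
\end{prop}

We may assume that no iterate of $f$ is parabolic or preserves a
distribution. Two prime divisors $\{P=0\}$ and $\{P'=0\}$ that are totally
invariant for an iterate would give an invariant foliation, by the level sets
of $P^{\deg P'}/P'^{\deg P}$. So there is at most one such divisor. Call it
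$B_X$, and set $B_X=0$ if there is none.

After iterating, $f$ preserves a component of the variety of ordered
splittings. Let $\pi:Y\to X$ be the normalization of $X$ in its function
field. This cover is Galois, with group $H\subset S_m$. The lift $F:Y\to Y$
commutes with $H$ and preserves each $E_i$. The group $H$ is transitive,
since otherwise $f$ would preserve a distribution. The reduced divisor
$B=\pi^{-1}(B_X)$ satisfies $F^*B=dB$, and it contains every prime divisor
that is totally invariant for an iterate of $F$. All local computations below
take place at general points of divisors.

We saturate the $E_i$ in $T_Y(-\log B)$. Let $R$ and $R_i$ be the zero
divisors of the determinants of $DF$ on $T_Y(-\log B)$ and on $E_i$. Note
that $R$ has no component in $B$.

\begin{lem}\label{L:refl}
  We have $T_Y(-\log B)=\bigoplus E_i$ in codimension one, $m=n$ and $H=S_n$.
  Each ramification divisor of $\pi$ is fixed pointwise by a transposition.
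  It is not contained in $B$ and is not tangent to any of the hyperplane
  fields $\bigoplus_{j\ne i}E_j$.
\end{lem}
\begin{proof}
  Let $D$ be the degeneracy divisor of $\bigoplus E_i\to T_Y(-\log B)$.
  Taking determinants gives
  \[
    R+D=\textstyle\sum_iR_i+F^*D .
  \]
  As $D$ is $H$-invariant, all components of $B$ have the same coefficient
  $\beta$ in $D$. We get $\beta\ge d\beta$, so $\beta=0$. A prime divisor $C$
  mapping into $D$ has coefficient $e_F(C)-1$ in $R$ and at least $e_F(C)$ in
  $F^*D$, so it lies in $D$. The components of $D$ are therefore totally
  invariant for an iterate, and $D=0$.

  Let $h\in H\setminus\{1\}$ fix a prime divisor $C$ pointwise. On the fiber
  of $T_Y(-\log B)$ at a general point of $C$, it acts trivially if
  $C\subset B$, and as a reflection otherwise. It also permutes the summands
  nontrivially. Hence $C\not\subset B$, the summands are lines, and $h$ is a
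  transposition $(ij)$. The tangent space of $C$ contains $E_l$ for
  $l\ne i,j$ but contains neither $E_i$ nor $E_j$, which gives the last
  assertion. Since $X$ is smooth and simply connected, such elements $h$
  generate $H$. A transitive group generated by transpositions is $S_n$.
\end{proof}

Let $\omega_i$ be a local generator of the logarithmic $1$-forms vanishing on
$\bigoplus_{j\ne i}E_j$. Recall that a point is \emph{exceptional} for a map
of a curve if its backward orbit is finite.

\begin{lem}\label{L:int}
  There are a rational map $g$ of $\P^1$ and an $S_n$-equivariant dominant
  map $p=(p_1,\dots,p_n):Y\dto(\P^1)^n$ with $p_i\circ F=g\circ p_i$. The map
  $p_i$ is a first integral of $\omega_i$ with irreducible general fiber.
  If $c$ is exceptional for $g$, then $p_i^*c$ is supported in $B$. Otherwise
  $p_i^*c$ is $m_c$ times a prime divisor not in $B$. Setting $m_c=\infty$ at
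  exceptional points, we have $\sum_c(1-1/m_c)<2$.
\end{lem}
\begin{proof}
  Since $f$ is not parabolic, $R=\sum R_i$ is nonzero, and by symmetry
  $R_1\ne0$. Let $C$ be a component of $R_1$. Along $C$ the map $DF$ is
  diagonal and has corank one. Its image is thus both $\ker\omega_1$ and the
  tangent space of $F(C)$, so $F(C)$ is an integral hypersurface of
  $\omega_1$. Components of preimages of integral hypersurfaces are integral,
  as one checks in coordinates where $F=(x_1^e,x_2,\dots,x_n)$. Since
  $C\not\subset B$, we obtain infinitely many of them. By Jouanolou's
  theorem~\cite{Jo}, a Pfaff equation on a projective manifold with
  infinitely many integral hypersurfaces has a rational first integral.

  The first integrals of $\omega_1$ form the function field of a curve $S$.
  We get $p_1:Y\dto S$ with irreducible general fiber, and $g:S\to S$ with
  $p_1\circ F=g\circ p_1$. Intersecting fibers with the polarization shows
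  that $\deg g=d$. A transposition fixing the index $1$ fixes pointwise a
  divisor that dominates $S$, by Lemma~\ref{L:refl}, so it acts trivially on
  $S$. Hence the maps $p_i=p_1\circ(1\,i)$ define an equivariant map $p$. It
  is dominant because the $\omega_i$ are independent.

  Put $D_c=p_1^*c$. The equality of cycles $F_*D_c=d^{n-1}D_{g(c)}$ holds for
  general $c$, and hence for all $c$ by specialization. A nonexceptional
  point has iterated preimages $c'$ for which $D_{c'}$ is prime and not in
  $B$. So its own fiber is $m_c$ times a prime divisor not in $B$. The
  components of an exceptional fiber are totally invariant for an iterate,
  so they lie in $B$.

  For nonexceptional $c$, let $e_c$ be the ramification index of $F$ along
  the support of $D_c$. Then $e_cm_{g(c)}=m_c\deg_cg$, and the
  Riemann--Hurwitz formula becomes
  \[
    (d-1)\Bigl(\chi(S)-\sum_c(1-1/m_c)\Bigr)
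    =\sum_{m_c<\infty}\frac{e_c-1}{m_c}.
  \]
  The right side is positive, because $C$ lies in a fiber. This gives
  $S=\P^1$ and the stated inequality.
\end{proof}

So $g$ has at most one exceptional point. Put $S^\circ=\P^1$ if there is
none. Otherwise place it at $\infty$ and put $S^\circ=\C$. The map $p$
descends to $\Phi:X\dto\Sym^n\P^1$ with $\Phi\circ f=g^{(n)}\circ\Phi$. It
remains to identify $\Phi$.

\begin{lem}\label{L:cover}
  The orbifold $(S^\circ,(m_c))$ is a quotient $M/K$, where $M$ is $\P^1$ or
  $\C$ and $K$ is finite. Moreover $X\setminus B_X=M^n/W$ for a subgroup
  $W\subset K^n\rtimes S_n$. The group $A=W\cap K^n$ surjects onto each
  factor $K$ and has no element with exactly one nontrivial coordinate.
\end{lem}
\begin{proof}
  A prime divisor not in $B$ is integral for at most one $\omega_i$. Near a
  general point of it, $p$ is therefore either a local isomorphism, or of the
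  form $(x_1^{m_c},x_2,\dots,x_n)$ over a divisor $\{z_i=c\}$. Let $Y'$ be
  the normalization of $(S^\circ)^n$ in $\C(Y)$. We have just seen that every
  prime divisor of $Y\setminus B$ is a divisor of $Y'$.

  The remaining prime divisors of $Y'$ form a finite set, stable under
  preimages by the finite map that $F$ induces on $Y'$. Such a divisor would
  be totally invariant for some $F^l$, with ramification index $d^l$. Then
  $(g^l)^{\times n}$ would fix its image in $(S^\circ)^n$ and have index
  $d^l$ along it. That image would be $\{z_i=c\}$ with $c$ exceptional, which
  is absurd. So $X\setminus B_X$ and $X'=Y'/S_n$ have the same prime
  divisors.

  If $S^\circ=\C$, then $B_X\ne0$ and both varieties are affine, so they are
  isomorphic. If $S^\circ=\P^1$, then $X'$ is projective and has no
  nonconstant functions, so $B_X=0$. Comparing the section rings of an ample
  divisor on $X'$ and of its transform on $\P^n$, we again get $X'=X$.

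  The cover $Y'\to(S^\circ)^n$ has index exactly $m_c$ along every divisor
  over $\{z_i=c\}$, and is unramified along all other divisors. Its
  restriction to a general coordinate line shows that the orbifold is good.
  The orbifold has positive Euler characteristic, so it is $M/K$ as stated.
  By Abhyankar's lemma and purity, the normalized pullback of $Y'$ to $M^n$
  is \'etale, hence trivial. Thus $Y'=M^n/A$ and $X'=M^n/W$. The map
  $M^n\to Y'$ is unramified in codimension one, so no element of $A$ has
  exactly one nontrivial coordinate. Finally, $A$ surjects onto each factor
  because $p_i$ has irreducible general fiber.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:split}]
  The group $W$ is generated by reflections, that is, by elements fixing a
  divisor pointwise. For $M=\P^1$ this holds because $\P^n$ is smooth and
  simply connected. For $M=\C$ the group $K$ consists of the $\kappa$th roots
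  of unity for some $\kappa$, and it holds because $\C^n/W$ is smooth.

  By Lemma~\ref{L:cover} every reflection in $W$ has the form
  $(z_i,z_j)\mapsto(az_j,a^{-1}z_i)$. Conjugating by an element of $K^n$, we
  may assume $S_n\subset W$. Then $A$ is generated by the permutations of
  elements $(a,a^{-1},1,\dots,1)$, where $a$ runs over a generating set of
  $K$. If $n\ge3$, the commutator of $(a,a^{-1},1,\dots)$ and
  $(b,1,b^{-1},\dots)$ is $([a,b],1,1,\dots)$. So $K$ is abelian and
  $A=\{\prod a_i=1\}$. If $n=2$, then $A$ projects isomorphically onto $K$.
  In both cases $A$ has index $|K|$ in $K^n$, so $\Phi$ has topological
  degree $|K|$.

  First let $M=\P^1$. Then $\Phi$ is a finite morphism of some algebraic
  degree $\kappa$, and $\kappa^n=|K|$. For $c\in\P^1$, the divisors
  containing $c$ form a hyperplane of $\Sym^n\P^1$. Its pullback by $\Phi$ is
  divisible by $m_c$, since $\pi$ is unramified along the fibers of the
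  $p_i$. Hence the exponent of $K$ divides $\kappa$. The order of a finite
  subgroup of $\mathrm{PGL}_2(\C)$ is at most twice its exponent, so
  $\kappa^n\le2\kappa$. Either $\kappa=1$ and $\Phi$ is linear, or
  $n=\kappa=2$ and $K$ is the Klein group. In the latter case three
  independent lines pull back to double lines, and $\Phi=[x^2:y^2:z^2]$.

  Now let $M=\C$, so that we may write $p_i=z_i^\kappa$. The invariants of
  $W$ are freely generated by the elementary symmetric functions
  $s_1,\dots,s_{n-1}$ of the $p_i$ and by $\ell=z_1\cdots z_n$. Hence
  $X\setminus B_X\simeq\C^n$, the divisor $B_X$ is a hyperplane, and
  $s_1,\dots,s_{n-1},\ell$ are polynomials on its complement with constant
  Jacobian.

  Fix a component of $B$ and let $a_i$ be the order of the pole of $p_i$
  along it. By Lemma~\ref{L:int} we have $a_i\ge0$, and $p_i$ is nonconstant
  on the component when $a_i=0$. So $dp_i/p_i$ generates the same line as
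  $\omega_i$ there, and these forms are a frame of $\Omega^1_Y(\log B)$. The
  initial terms of the $p_i$ along the component are therefore algebraically
  independent.

  Order the indices so that $a_1\ge\dots\ge a_n$, and group equal weights
  into blocks. The initial term of $s_j$ is the product of some complete
  blocks of variables with an elementary symmetric function of the next
  block. These terms, for $1\le j\le n$, are again algebraically independent.
  As $\pi$ is unramified along $B$, it follows that
  $\deg s_j=a_1+\dots+a_j$, and that the leading forms of
  $s_1,\dots,s_{n-1},\ell$ are algebraically independent. Since the Jacobian
  is constant, all these polynomials have degree one. Thus $a_1=1$ and
  $\kappa=\deg s_n=\sum a_i$. If $n\ge3$, then $a_2=0$, so $\kappa=1$ and
  $\Phi$ is linear. If $n=2$, then $\kappa\le2$, and for $\kappa=2$ we get
  $\Phi=(s_1,\ell^2)$, which is $[xz:y^2:z^2]$.
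\end{proof}

\section{Geometric structures of arbitrary order}\label{sec:struct}
Let $\Gamma_r$ be the group of $r$-jets of automorphisms of $(\C^n,0)$, and
let $\mathrm{Fr}_r\to X$ be the principal $\Gamma_r$-bundle of $r$-jets of
local biholomorphisms $(\C^n,0)\to X$. A \emph{structure} is a nonconstant
equivariant rational map $\sigma$ from $\mathrm{Fr}_r$ to a variety with an
algebraic action of $\Gamma_r$. We say that $f$ preserves it if
$\sigma(f\circ u)=\sigma(u)$ for general $u$. A web is a structure with
$r=1$, so the next result contains the part of the Main Theorem concerning
webs.

\begin{prop}\label{P:struct}
  If $f$ preserves a structure, then $f$ is special.
\end{prop}
\begin{proof}
  A nonconstant rational function on $X$ cannot be $f$-invariant, as
  composition with $f$ multiplies its degree by $d$. By Rosenlicht's theorem,
  $\sigma$ therefore takes its general values in one orbit $\Gamma_r/G$, with
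  $G\ne\Gamma_r$. It defines a reduction of $\mathrm{Fr}_r$ to $G$ over a
  Zariski open set $U$. Let $G_1\subset\GL_n$ be the image of $G$.

  If $G_1$ is reducible, apply Lemma~\ref{L:dist}. Otherwise $G_1$ is
  reductive. If $\C^n$ has several isotypic components under the identity
  component $G_1^0$, apply Proposition~\ref{P:split}. So assume there is only
  one.

  Call a prime divisor \emph{regular} if it meets $U$. Suppose that for each
  prime divisor $C$ the index $e_{f^m}(D)$ is the same for all $m\ge0$ and
  all regular $D$ with $f^m(D)=C$. Call this number $\nu(C)$, and set
  $\nu(C)=\infty$ if there is no such $D$. The divisors of infinite weight
  form a finite set stable under preimages, so $f$ permutes them. These
  weights show that $f$ is parabolic, and Lemma~\ref{L:par} applies.

  In the remaining case, two regular divisors are mapped by iterates of $f$
  onto the same divisor, with indices $e\ne e'$. Compose one iterate with a
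  local inverse of the other. In suitable coordinates centered at two points
  of $U$, we find that the branches of
  \[
    h(x)=(x_1^a,x_2,\dots,x_n),\qquad a=e/e'\ne1,
  \]
  preserve $\sigma$. We shall derive a contradiction.

  Write $Dh$ in holomorphic $G_1$-frames along the curve
  $x=(t^{e'},0,\dots,0)$. We get an element of $G_1(\C((t)))$ with elementary
  divisors $(t^{e-e'},1,\dots,1)$. By the Cartan decomposition~\cite{IM},
  $G_1^0$ contains a conjugate of the group
  $\{\operatorname{diag}(t,1,\dots,1)\}$. Its nontrivial weight has
  multiplicity one, so $G_1^0$ is irreducible.

  Let $\C^n=L\oplus L'$ be the weight decomposition, with $L$ a line. It
  induces a grading of the Lie algebra of $G_1$, with pieces
  $\fg^-\subset\Hom(L,L')$, $\fg^0$ and $\fg^+\subset\Hom(L',L)$. The
  subspace $L+\fg^-L$ is invariant, so $\fg^-=\Hom(L,L')$. Dually
  $\fg^+=\Hom(L',L)$. Taking brackets gives $G_1=\GL_n$.

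  Levi subgroups of $\Gamma_r$ are conjugate, so we may assume that $G$
  contains the linear maps. Its Lie algebra is then a sum of
  $\GL_n$-submodules $\fg_j\subset V_j$, where $V_j$ is the space of
  homogeneous vector fields of degree $j+1$. Each $V_j$ is the sum of two
  nonisomorphic irreducible modules: the divergence free fields and the
  multiples of the radial field. For $j\ge1$ the brackets
  \[
    [x_2^2\partial_2,x_2^{j+1}\partial_1]=(j+1)x_2^{j+2}\partial_1,\qquad
    [x_2^2\partial_1,x_1^{j+1}\partial_1]=(j+1)x_1^jx_2^2\partial_1
  \]
  show that $[V_1,V_j]=V_{j+1}$. Since $G\ne\Gamma_r$, we conclude that
  $r\ge2$ and that $\fg_1$ lies in one of the two summands of $V_1$.

  Accordingly, $\sigma$ induces on $U$ either a holomorphic connection on
  $K_X$ or a holomorphic projective connection, and $h$ preserves it. In
  terms of Christoffel symbols, put $\theta=\sum_i\Gamma^i_{i1}$ in the first
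  case and $\theta=\Gamma^1_{11}-2\Gamma^2_{12}$ in the second. This is a well
  defined holomorphic function in each of the two charts, and invariance
  gives
  \[
    \theta_{\rm source}=ax_1^{a-1}\,\theta_{\rm target}\circ h+\frac{a-1}{x_1}.
  \]
  As $a>0$ and $a\ne1$, the right side is unbounded when $x_1\to0$. This is
  the desired contradiction.
\end{proof}

\section{Holomorphic forms along backward orbits}\label{sec:forms}
We recall some standard facts~\cite{DS,BD1,BD2}. The measure $\mu$ is mixing
and satisfies $f^*\mu=d^n\mu$. It integrates quasi-plurisubharmonic functions
and gives no mass to local proper analytic sets. Its exponents are positive.
Let $(\hat X,\hat f,\hat\mu)$ be the natural extension, whose points are
backward orbits $\hx=(x_{-m})_{m\ge0}$. The conditional measure $P_x$ on the
orbits with $x_0=x$ gives mass $d^{-nm}$ to each initial segment of length
$m$. We work in a fixed affine chart with its Euclidean metric. By the
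integrability just recalled, this changes norms along typical orbits only by
subexponential factors.

Fix $0<\delta<\chi_1$. A \emph{branch} over a ball $B$ is a sequence
$a=(g_m)_{m\ge0}$ of holomorphic maps on $B$ with $g_0=\mathrm{id}$,
$f\circ g_{m+1}=g_m$ and $\operatorname{Lip}g_m\le Ce^{-\delta m}$. If $\cA$
is a measurable set of branches with a common constant $C$, we call
$\cA\times B$ a \emph{box}. We embed it in $\hat X$ by
$(a,x)\mapsto(g_m(x))_m$. On a box, $\hat\mu$ is the product of a measure on
$\cA$ with $\mu|_B$. By~\cite{BD1}, countably many boxes cover $\hat X$ up to
a null set.

Fix $0<k<n$ and put $\lambda=\chi_1+\dots+\chi_k$. Let
$Q(x)\subset\bigwedge^kT_xX$ be the Oseledets space of the smallest exponent
$\lambda$. It depends only on $x$, not on a backward orbit. Its dimension $N$
is at least $2$ exactly when $\chi_k=\chi_{k+1}$.

The forms in the next lemma are related to the normal forms of~\cite{BDM},
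but are simpler to construct directly.

\begin{lem}\label{L:forms}
  To almost every $\hx$ one can measurably attach a space $E(\hx)$ of germs
  of holomorphic $k$-forms at $x_0$ such that $f^*E(\hat f\hx)=E(\hx)$ and
  evaluation $E(\hx)\to Q(x_0)^*$ is an isomorphism. On any box
  $\cA\times B$, for almost every $(a,x)$, the space $E(a,x)$ consists of the
  germs of a space $E_a$ of bounded forms on $B$ that depends only on $a$.
\end{lem}
\begin{proof}
  Let $\hx=(a,x_0)$ be typical. Define $E(\hx)$ as the space of uniform
  limits, near $x_0$, of sequences $g_m^*\alpha_m$. Here the $\alpha_m$ are
  $k$-forms with constant coefficients and
  $\limsup\frac1m\log\|\alpha_m\|\le\lambda$. Equivariance is clear.

  For $y\in B$ write $M_m(y)=\bigwedge^kDg_m(y)=A_m(y)\cdots A_1(y)$, where
  $A_j(y)=\bigwedge^kDf(g_j(y))^{-1}$. Put
  $A_{m,j}=A_m(x_0)\cdots A_{j+1}(x_0)$ and
  $\Delta_j(y)=A_j(y)-A_j(x_0)$. Then $\|\Delta_j\|=O(e^{-\delta j/2})$
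  uniformly on $B$, and
  \begin{equation}\label{e:var}
    M_m(y)=A_{m,0}+\sum_{j=1}^mA_{m,j}\Delta_j(y)M_{j-1}(y).
  \end{equation}
  Let $\pr_j$ be the projection onto $Q(x_{-j})$ along the other Oseledets
  spaces. There is $\gamma>0$ such that, for every $\varepsilon>0$ and with
  constants depending on $\hx$ and $\varepsilon$,
  \begin{gather*}
    \|A_{m,j}\|\le Ce^{\varepsilon j-(m-j)(\lambda-\varepsilon)},\qquad
    \|A_{j,0}^{-1}\pr_j\|\le Ce^{j(\lambda+\varepsilon)},\\
    \|A_{m,j}(1-\pr_j)\|\le Ce^{\varepsilon j-(m-j)(\lambda+\gamma)}.
  \end{gather*}
  Take $\varepsilon$ small compared with $\gamma$ and $\delta$. Gronwall's
  lemma applied to~\eqref{e:var} gives
  $\|M_m\|=O(e^{-m(\lambda-\varepsilon)})$ on $B$. Hence the series
  \[
    H(y)=\pr_0+\sum_{j\ge1}A_{j,0}^{-1}\pr_j\Delta_j(y)M_{j-1}(y)
  \]
  converges uniformly and geometrically. It defines a holomorphic $k$-form on
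  $B$ with values in $Q(x_0)$, and $H(x_0)=\pr_0$. Splitting~\eqref{e:var}
  according to $\pr_m$ and $1-\pr_m$, we find $\gamma'>0$ with
  \[
    M_m(y)=A_{m,0}H(y)+O(e^{-m(\lambda+\gamma')})\quad\text{on }B .
  \]
  It follows that a sequence $g_m^*\alpha_m$ as above converges at $x_0$ if
  and only if it converges uniformly on $B$, and that its limit is
  $\ell\circ H$ for some $\ell\in Q(x_0)^*$. Every $\ell$ occurs: take
  $\alpha_m=\ell\circ A_{m,0}^{-1}\pr_m$. The set of uniform limits on $B$
  depends only on $a$, which completes the proof.
\end{proof}

We shall use the invariance principle of Ledrappier~\cite{Le}; see
also~\cite{AV2}. Let $\theta$ be an invertible transformation preserving a
standard probability measure. Let $\cB$ be a $\sigma$-algebra with
$\theta^{-1}\cB\subset\cB$ whose iterates generate. Let $c$ be a
$\cB$-measurable linear cocycle with $\log\|c^{\pm1}\|$ integrable and all
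exponents equal. Then every $c$-invariant measurable family of probability
measures on projective space is $\cB$-measurable. The complex case follows
from the real one by lifting measures to circle invariant measures on
$\P(\R^{2N})$.

\begin{lem}\label{L:inv}
  There is an $f$-equivariant measurable family of probability measures
  $\eta_x$ on $\P(Q(x))$ with the following property. Up to a null set,
  $\hat X$ is covered by countably many boxes on each of which the measure
  induced by $\eta_x$ on $\P(E_a^*)$ depends only on $a$.
\end{lem}
\begin{proof}
  By compactness there is an equivariant family $\eta_{\hx}$ over $\hat X$.
  The cocycle on $Q$ depends only on $x_0$ and has a single exponent. By the
  invariance principle, $\eta_{\hx}$ depends only on $x_0$.

  We now apply the principle in the opposite time direction, using a version
  of the partitions of Ledrappier and Strelcyn~\cite{LS}. Choose a box
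  $\hat S=\cA\times B$ of positive measure whose branches are defined, with a
  common constant, on the doubled ball $2B$. Take $B$ small and centered at a
  nonperiodic point of the support of $\mu$. Then
  $\operatorname{Lip}g_m\le1/4$ and $g_m(2B)\subset2B$ whenever $m\ge1$ and
  $g_m(B)$ meets $B$. Choosing the radius outside a Lebesgue null set, we
  also have
  \begin{equation}\label{e:thin}
    \sum_m\mu\{\operatorname{dist}(\cdot,\partial B)\le e^{-\delta m/2}\}
    <\infty .
  \end{equation}

  Let $\theta=\hat f^{-\rho}$ be the first return map of $\hat f^{-1}$ to
  $\hat S$. Let $\cB$ be generated by the functions $a\circ\theta^j$ and
  $\rho\circ\theta^j$, $j\ge0$. Its iterates generate, because the branches
  contract. With $a'=a\circ\theta$, the isomorphism
  $c=g_\rho^*:E_{a'}\to E_a$ depends only on $(a,\rho,a')$, so it is
  $\cB$-measurable.

  For the supremum norms on $2B$ we have $\|c\|\le1$. Choose measurable bases
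  in which these norms are uniformly comparable to the Euclidean norm.
  Evaluation conjugates the transpose of $c$ to the cocycle induced by
  $Df^{-1}$ on $Q$, which is integrable. So $\log|\det c|$ is bounded above
  and cohomologous to an integrable function, and is therefore integrable.
  Hence $\log\|c^{\pm1}\|$ is integrable, and all exponents of $c$ are equal.
  By the invariance principle, the measure induced by $\eta$ on $\P(E_a^*)$
  is $\cB$-measurable.

  By~\eqref{e:thin} and the Borel--Cantelli lemma, for almost every
  $(a,x)\in\hat S$ there is a ball $B'\ni x$, from a fixed countable basis,
  such that no $g_m(B')$ meets $\partial B$. By uniqueness of the
  continuation of inverse branches, all points of $\{a\}\times B'$ then
  return to $\hat S$ at the same times and with the same labels in $\cA$. So
  $\{a\}\times B'$ lies in an atom of $\cB$. This gives the required boxes
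  covering $\hat S$. Their images under the iterates of $\hat f$, suitably
  subdivided, cover almost all of $\hat X$.
\end{proof}

\section{From measurable to algebraic structures}\label{sec:alg}
In this section and the next we assume that $f$ is not special. The use of
Siu's theorem in the following proof is inspired by the work of Dujardin,
Favre and Gauthier in dimension one~\cite{DFG}.

\begin{lem}\label{L:alg}
  Let $\cV$ be the vector bundle associated with $\mathrm{Fr}_r$ by an
  algebraic representation of $\Gamma_r$. Let $I_x\subset\cV_x$ be an
  $f$-equivariant measurable family of subspaces. Suppose it agrees, on a set
  of positive measure, with a holomorphic subbundle $I'$ defined on a ball
  $B$. Then for almost every $x$, the space $I_x$ is invariant under all
  germs of automorphisms of $(X,x)$.
\end{lem}
\begin{proof}
  Trivialize $\cV$ over the affine chart by translations. Let $w$ be a
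  holomorphic Pl\"ucker vector of $I'$. Shrinking $B$, we may assume that its
  coordinate $w^0$ equals $1$ and that $w$ is bounded. Fix another coordinate
  $h=w^i$. We claim that $h$ is an algebraic function.

  Choose a box $\cA\times B_1$ of positive measure with $B_1\Subset B$, such
  that $I=I'$ on a set $A\subset B_1$ of positive measure. Let $\psi\ge0$ be
  a test function on $B$ equal to $1$ near $\overline{B_1}$. By mixing, the
  set of $(a,x)\in\cA\times A$ with $g_m(x)\in A$ has measure at least some
  $c>0$ for all large $m$. So at least $cd^{nm}$ of the inverse branches $g$
  of $f^m$ coming from $\cA$ satisfy $\mu(A\cap g^{-1}A)>0$. Call these
  branches \emph{good}. For large $m$, a good branch is a contraction and
  $\psi=1$ on $g(B_1)$. It also preserves $I'$, since it does so on a set of
  positive measure.

  Let $p_m$ be the component of $\tilde f^m(1,y)$ that is the denominator in
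  our chart, and put $J_m=p_m^{n+1}\Jac f^m$. For a large fixed integer $s$,
  the vector
  \[
    w_m(y)=(p_mJ_m)^s\,f^m_*w(y)
  \]
  is a polynomial, independent of $m$, in $w$ and in derivatives of
  $\tilde f^m(1,y)$. Hence $\log\|w_m\|\le Cd^m$ on $B$.

  Now let $y=g(x)$, with $g$ good and $x$ the center of $B_1$. Then
  $|p_m(y)|\ge e^{-Cd^m}$ and $|\Jac f^m(y)|\ge1$. The action of $g$ on $\cV$
  at $x$ has norm at most $C^m$, and $w_m(y)$ is proportional to $w(x)$. So
  $\log|w_m^0(y)|\ge-Cd^m$, after increasing $C$. The plurisubharmonic
  functions $d^{-m}\log(|w_m^0|^2+|w_m^i|^2)$ are therefore bounded in
  $L^1_{\rm loc}(B)$.

  Consider the meromorphic maps
  $G_m=(f^m,w_m^i/w_m^0):B\dto X\times\P^1$. Let $\Omega$ be the sum of the
  Fubini--Study forms of the two factors. The pullback by $f^m$ of the first
  form, divided by $d^m$, has uniformly bounded local potentials, and the
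  second form has square zero. By the Chern--Levine--Nirenberg inequality,
  $G_m^*\Omega^j$ has mass $O(d^{mj})$ on compact subsets of $B$.

  The positive currents $T_m=d^{-nm}(G_m)_*\psi$ thus have bounded mass. By
  the Cauchy--Schwarz inequality, for every test form $\alpha$ we have
  \[
    |\langle dT_m,\alpha\rangle|\le C_\alpha d^{-nm}
    \Bigl(\int i\partial\psi\wedge\bar\partial\psi\wedge G_m^*\Omega^{n-1}
    \Bigr)^{1/2}
    \Bigl(\int_{\operatorname{supp}\psi}G_m^*\Omega^n\Bigr)^{1/2}
    =O(d^{-m/2}).
  \]
  Any limit $T$ is therefore a positive closed $(1,1)$-current on
  $X\times\P^1$. For a good branch we have $G_m(g(x))=(x,h(x))$, so $T$
  dominates $c$ times the graph of $h$ over $B_1$. By Siu's
  theorem~\cite{Siu}, the points where $T$ has Lelong number at least $c$
  form a proper algebraic subset. It contains this graph, which proves the
  claim.

  The Zariski closure of the graph of $I'$ is thus an irreducible
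  multisection of the Grassmann bundle of $\cV$. It is invariant under some
  $f^m$, because a good branch preserves $I'$. It defines an equivariant
  rational map from $\mathrm{Fr}_r$ to a symmetric power of a Grassmannian.
  By Proposition~\ref{P:struct} this map is constant. As $\Gamma_r$ is
  connected, each subspace in the resulting finite set is
  $\Gamma_r$-invariant. The conclusion holds on $A$, and hence almost
  everywhere by ergodicity.
\end{proof}

Let $\Sigma(\hx)$ be a finite union of finite dimensional spaces of germs at
$x_0$ of holomorphic tensors, or tuples of tensors, of a fixed type. Suppose
it depends measurably on $\hx$ and that $f^*\Sigma(\hat f\hx)=\Sigma(\hx)$.
We call $\Sigma$ \emph{admissible} if almost all of $\hat X$ is covered by
countably many sets $\cA\times A$ of the following kind: $A$ is a measurable
subset of the base $B$ of a box $\cA\times B$, and on $\cA\times A$ the set
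$\Sigma$ consists of the germs of a set $\Sigma_a$ of tensors on $B$ depending
only on $a$.

\begin{prop}\label{P:dense}
  Let $\Sigma$ be admissible. The following holds for almost every $x$. If a
  polynomial in the jets at $x$ vanishes on $\Sigma(\hx)$ for $P_x$-almost
  every $\hx$, then for every germ $h$ of automorphism of $(X,x)$ it vanishes
  on $h^*\Sigma(\hx)$ for $P_x$-almost every $\hx$.
\end{prop}
\begin{proof}
  Fix bounds on the order of the jets and the degree of the polynomials. The
  polynomials then form a bundle $\cV$ as in Lemma~\ref{L:alg}. Let
  $I_x\subset\cV_x$ consist of those that vanish on $\Sigma(\hx)$ for
  $P_x$-almost every $\hx$. Since $P_{f(x)}\ge d^{-n}\hat f_*P_x$, we have
  $I_{f(x)}\subset f_*I_x$. By invariance of $\mu$ the dimensions agree
  almost everywhere, so $I$ is equivariant.

  Consider one of the sets $\cA\times A$. Choose countably many measurable
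  selections $a\mapsto\varphi^a$ that are dense in $\Sigma_a$, and take their
  essential ranges in the separable Fr\'echet space of holomorphic tensors on
  $B$. A polynomial at $x$ vanishes on $\Sigma_a$ for almost every $a$ if and
  only if it vanishes on these ranges. So each set $\cA\times A$ imposes on
  $I_x$ the condition of annihilating a fixed collection of holomorphic
  sections of $\cV^*$.

  For each $x$, finitely many of these sets suffice to cut out $I_x$. The
  same finite collection works for a set of $x$ of positive measure. The
  annihilator of a collection of holomorphic sections is a subbundle outside
  a proper analytic set, which has measure zero. So Lemma~\ref{L:alg} applies.
\end{proof}

\section{Ruling out a repeated exponent}\label{sec:simple}
Suppose now that $\chi_k=\chi_{k+1}$, so that $N\ge2$, while $f$ is not
special. We shall reach a contradiction. By ergodicity, either $\eta_x$
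charges a proper subspace for almost every $x$, or it does so for almost no
$x$.

\begin{lem}\label{L:proper}
  For almost every $x$, the measure $\eta_x$ charges no proper subspace.
\end{lem}
\begin{proof}
  Suppose otherwise. Among the charged subspaces of least dimension, only
  finitely many have maximal mass. Call them $Q_1(x),\dots,Q_l(x)$. Let
  $\Sigma(\hx)$ be the set of forms in $E(\hx)$ whose value at $x_0$ vanishes
  on some $Q_i(x_0)$. It is admissible by Lemma~\ref{L:inv}, and it contains
  a form $\varphi$ with $\varphi(x_0)\ne0$.

  Pick nonzero vectors $v_i\in Q_i(x)$. The polynomial
  $\varphi\mapsto\prod_i\varphi(x)(v_i)$ vanishes on $\Sigma(\hx)$ for
  $P_x$-almost every $\hx$. By Proposition~\ref{P:dense},
  $\prod_i\varphi(x)(gv_i)=0$ for all $g\in\GL_n$. One factor must vanish for
  all $g$. As $\bigwedge^k\C^n$ is irreducible, $\varphi(x)=0$, a
  contradiction.
\end{proof}

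A measure on $\P^{N-1}$ that charges no proper subspace determines a
Hermitian norm up to scale. Indeed, $\int\log\|v\|\,d\eta$ is a proper and
strictly geodesically convex function on the space of unimodular Hermitian
norms, so it has a unique minimum. We thus obtain equivariant conformal
classes of norms on $Q(x)$ and on $E(\hx)$. On the boxes of
Lemma~\ref{L:inv}, the latter depends only on $a$.

For an orthonormal basis $\varphi_1,\dots,\varphi_N$ of $E(\hx)$, put
\[
  b_{\hx}(z,w)(u,v)=\sum_i\varphi_i(z)(u)\,\overline{\varphi_i(w)(v)} .
\]
This is well defined up to a positive constant, and holomorphic in
$(z,w)\in X\times\overline X$. Choose nonzero orthogonal vectors
$v_1,v_2\in Q(x)$. Then
\begin{equation}\label{e:orth}
  b_{\hx}(x,x)(v_1,v_2)=0\quad\text{for $P_x$-almost every }\hx .
\end{equation}
This relation is not holomorphic, so Proposition~\ref{P:dense} does not apply
to it directly.

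Let $Z\subset X\times\overline X$ be a connected, locally closed complex
submanifold of least dimension such that $A_Z=\{x:(x,x)\in Z\}$ has positive
measure. By minimality, almost every $(x,x)$ with $x\in A_Z$ avoids any given
nowhere dense analytic subset of an open part of $Z$. Since $\mu$ charges no
proper submanifold, both projections of $Z$ are submersions at almost all
these points. In particular $\dim Z\ge n$. The next two lemmas exclude both
possibilities.

\begin{lem}
  We cannot have $\dim Z>n$.
\end{lem}
\begin{proof}
  We first extend~\eqref{e:orth} along $Z$. For a finite collection $J$ of
  the boxes of Lemma~\ref{L:inv}, let $L_J(z,w)$ be the span of the values at
  $(z,w)$ of the essential ranges of $a\mapsto b_a$ on these boxes. For almost
  every $x\in A_Z$, and every $J$ consisting of boxes whose bases contain
  $x$, the rank of $L_J$ is constant on $Z$ near $(x,x)$. Fix such an $x$,
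  and choose $J$ for which this rank is largest. Adding a box to $J$ then
  does not change $L_J$ on $Z$ near $(x,x)$. By~\eqref{e:orth}, the tensor
  $v_1\otimes\bar v_2$ extends to a local holomorphic section $c$ of the
  annihilator of $L_J$. This section annihilates the germ of $b_{\hx}$ along
  $Z$, for $P_x$-almost every $\hx$.

  If $\dim Z>n$, there is an embedded holomorphic disc $\gamma$ with
  $\gamma(0)=x$ and $(\gamma(t),x)\in Z$. Write
  $c(\gamma(t),x)=\sum_lc_l(t)\otimes\bar e_l$, where $(e_l)$ is a basis of
  $\bigwedge^k\C^n$. Let $\cC$ be the finite dimensional space of vector
  valued functions spanned by the $c_l$. It does not depend on $\hx$. We have
  \[
    \sum_i\varphi_i(\gamma(t))(u_i(t))=0,\qquad\text{where }
    u_i=\sum_l\overline{\varphi_i(x)(e_l)}\,c_l\in\cC .
  \]
  The vectors $u_i(0)=\overline{\varphi_i(x)(v_2)}\,v_1$ are not all zero.
  So for almost every $\hx$, the linear map
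  \begin{equation}\label{e:pair}
    E(\hx)\otimes\cC\to\C\{t\},\qquad
    \varphi\otimes u\mapsto\varphi(\gamma(t))(u(t))
  \end{equation}
  is not injective. This says that the maximal minors of a matrix of Taylor
  coefficients vanish. These minors are polynomials in the jets at $x$ of
  $N$-tuples of elements of $E(\hx)$. By Proposition~\ref{P:dense}, applied
  to $\Sigma=E^N$, the map~\eqref{e:pair} remains noninjective when $E(\hx)$
  is replaced by $h^*E(\hx)$. Since the spaces of polynomials involved are
  finite dimensional and countable in number, we may fix one $\hx$ for which
  this holds for all $h$.

  Shrink the disc so that the $\varphi_i(\gamma(t))$ are linearly independent
  for each $t$. For $g\in\GL_n$ consider the functional
  $\ell_{t,g}(\varphi\otimes u)=\varphi(\gamma(t))(gu(t))$ on
  $E(\hx)\otimes\cC$. The group $\GL_n$ spans the endomorphisms of
  $\bigwedge^k\C^n$. So if $\sum\varphi_i\otimes u_i$ is killed by all these
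  functionals, then $\sum\varphi_i(\gamma(t))\otimes u_i(t)=0$ for all $t$,
  and every $u_i$ is zero. We can therefore choose pairs $(t_j,g_j)$, with
  the $t_j$ distinct and nonzero, such that the $\ell_{t_j,g_j}$ form a basis
  of the dual space. For fixed $t_j$ this is a Zariski open condition on the
  $g_j$, so we may take them arbitrarily close to the identity.

  By interpolation there is a polynomial map $h$, close to the identity on
  compact sets, that fixes $x$ and each $\gamma(t_j)$ and has
  $Dh(\gamma(t_j))=g_j$. Evaluating at the $t_j$ shows that~\eqref{e:pair} is
  injective for $h^*E(\hx)$. This is a contradiction.
\end{proof}

\begin{lem}
  We cannot have $\dim Z=n$.
\end{lem}
\begin{proof}
  If $\dim Z=n$, then part of $Z$ is the graph of an antiholomorphic local
  diffeomorphism that fixes a set of positive measure. Conjugate it by local
  branches of the maps $f^{-j}\circ f^m$. We get a countable family of such
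  diffeomorphisms, and by ergodicity almost every point is fixed by one of
  them. Two distinct antiholomorphic maps on a connected open set agree only
  on a null set. So for almost every $x$ we obtain a well defined germ
  $\tau_x$ fixing $x$, and $f\circ\tau_x=\tau_{f(x)}\circ f$. For the same
  reason $\tau_x^2=\mathrm{id}$.

  With $\tau=\tau_{x_0}$, define
  \[
    \beta_{\hx}(z)(u,v)=b_{\hx}(z,\tau(z))(u,D\tau(z)v).
  \]
  This is a holomorphic field of bilinear forms on $\bigwedge^kTX$, and the
  family of lines $\C\beta_{\hx}$ is admissible. By~\eqref{e:orth} we have
  $\beta_{\hx}(x)(v_1,v_2')=0$, where $v_2'=D\tau(x)v_2$.
  Proposition~\ref{P:dense} gives $\beta_{\hx}(x)(gv_1,gv_2')=0$ for all
  $g\in\GL_n$.

  A general conjugate of a regular one-parameter subgroup of $\GL_n$ moves
  the lines $\C v_1$ and $\C v_2'$ towards one and the same decomposable
  line. All decomposable lines are equivalent under $\GL_n$. Hence
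  $\beta_{\hx}(x)(v,v)=0$ for every decomposable $v$. If $v$ is a product of
  vectors fixed by the antilinear involution $D\tau(x)$, this reads
  $\sum_i|\varphi_i(x)(v)|^2=0$. Such products span $\bigwedge^kT_xX$, so all
  $\varphi_i(x)$ vanish. This contradicts Lemma~\ref{L:forms}.
\end{proof}

Thus a map that is not special has $\chi_1<\dots<\chi_n$. Together with
Proposition~\ref{P:struct}, this proves the direct part of the Main Theorem.

\section{The converse and further remarks}\label{sec:remarks}
A fibered map preserves the foliation by the fibers of a linear projection.
The map $g^{(n)}$ preserves the web of hyperplanes formed by the divisors
containing a given point, and a symmetric map preserves the pullback of this
web by $\Phi$. In cases (iii) and (iv), an eigenvector of the linear part of
the map upstairs gives an invariant linear foliation, and its image under $q$
is an invariant web.

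In cases (ii)--(iv), the maps $\Phi$, $q$ and $(\P^1)^n\to\Sym^n\P^1$ are
finite-to-one and locally biholomorphic almost everywhere, for the measures
of maximal entropy on their sources. They therefore preserve entropy and
exponents. Since the measure of maximal entropy on $\P^n$ is
unique~\cite{BD2}, all exponents of $f$ equal the exponent of $g$ in
case~(ii), $\frac12\log d$ in case~(iii), and $\log d$ in case~(iv). This
completes the proof of the Main Theorem.

The method also yields a rigidity statement for the Oseledets filtration.
Suppose that a nonzero proper member of the forward filtration agrees with a
local holomorphic distribution on a set of positive measure. By
Lemma~\ref{L:alg}, $f$ is special. Its exponents are not all equal, so an
iterate of $f$ is fibered.

The Main Theorem does not say which fibered maps have a repeated exponent.
Both behaviors occur, already for products of two polynomials of the same
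degree, and in that case the coincidence is a numerical condition on the two
factors. It would be interesting to describe the general fibered case. One
can also ask for an analogue for other equilibrium states, and for polarized
endomorphisms of other varieties.

\end{document}
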